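\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MO}{\mathbf{E}\,}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\la}{\lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}
\title{Heat equation and Fourier law for a Hamiltonian system of oscillators and carriers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a one-dimensional lattice of $N$ anharmonic oscillators or classical spins, which exchange energy with a gas of particles moving in a periodic network of channels. The system is autonomous and Hamiltonian, and the interaction is smooth and local. As for a billiard, the flow is singular on a null set: the junctions of the network scatter the particles by a baker's map. There is no noise and no external force, and no parameter except $N$ tends to a limit. For the isolated system we prove that local equilibrium propagates on times of order $N^2$ and that the temperature obeys a nonlinear heat equation. For a lattice of spins placed between two reservoirs of arbitrary temperatures we prove that the stationary regime is in local equilibrium and satisfies the Fourier law. The conductivity is given by the Green-Kubo formula.
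\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivation and set up}

Bonetto, Lebowitz and Rey-Bellet \cite{BLR} asked for a derivation of the Fourier law and of the Green-Kubo formula in any model with deterministic, for instance Hamiltonian, dynamics. Such a derivation has to produce a temperature, that is, local equilibrium. It then has to show that the energy flow is proportional to the gradient of this temperature.

Most rigorous results concern oscillators perturbed by noise, see e.g. \cite{BLL,BO,BLLO}. Dymov \cite{Dym} couples every oscillator of a lattice to a Langevin thermostat, which represents a surrounding medium. In a weak coupling limit he obtains relations that have the form of the two laws. He points out that they are not these laws: the temperatures are imposed by the medium, and energy is not conserved.

For deterministic systems the known results are of three kinds.

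{\it i) Independent particles.} Diffusion is established for the Lorentz gas \cite{LS,BS} and for its solvable version, the multibaker chain \cite{Gas,TG}. The particles do not exchange energy, so there is no local thermal equilibrium \cite{DD}. To restore it, one lets them interact with a mechanical degree of freedom in each cell \cite{MLL,EY}. Local equilibrium has been proved for versions of such models in which the exchange of energy is random \cite{RY,LNY}.

{\it ii) Hamiltonian systems with an additional limit.} Weakly coupled geodesic flows lead to a stochastic equation for the energies \cite{DL}. Hard spheres lead to the equations of a heat conducting fluid in the low density limit \cite{BGS,DHM}.

{\it iii) Non-Hamiltonian systems.} Diffusion is proved in \cite{BK} for coupled maps with a conserved quantity. Canestrari, Liverani and Olla \cite{CLO} derive the heat equation for the mean energy of a harmonic chain in an external chaotic magnetic field. The time scale of this field is at most $N^{-\alpha}$, $\alpha>6$.

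We know of no published derivation for a fixed autonomous Hamiltonian system with interaction, in which only the size tends to infinity. The present work gives one. We replace the thermostats of \cite{Dym} by a mechanical medium, a multibaker gas, and couple it to the oscillators by a smooth Hamiltonian.

\smallskip
{\bf The network.} Five oriented channels, numbered $0,\ldots,4$, start at each vertex $x$ of a one-dimensional lattice. They are the channels $L_x$ to $x-1$ and $R_x$ to $x+1$, both of length $1$, a {\it passive loop} of length $\sqrt2$, and two {\it active loops} $(x,+)$, $(x,-)$ of length $3$. The channels that end at $x$, namely $R_{x-1}$, $L_{x+1}$ and the three loops, are also numbered $0,\ldots,4$ in this order. Their total length is $\ell=8+\sqrt2$. The pair $R_x,L_{x+1}$ is called an {\it edge}.

A {\it carrier} has a coordinate $s$ along its channel, a conjugate momentum $p>0$, and a transversal canonical pair $(\xi,\eta)\in(0,1)^2$. If it arrives at a vertex through the channel number $j$, it keeps its momentum and leaves through the channel number $k$, where
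\begin{equation}\label{baker}
k=\lfloor 5\xi\rfloor,\qquad (\xi,\eta)\mapsto\big(5\xi-k,\ (\eta+j)/5\big).
\end{equation}
Off the cut lines this rule is one-to-one and preserves area. We remove these lines from the ends of the channels and glue the channels by (\ref{baker}). The result is a smooth four-dimensional symplectic manifold, the phase space of one carrier.

\smallskip
{\bf The Hamiltonian.} Each vertex carries a {\it site}, a system with one degree of freedom $z_x\in Z$ and Hamiltonian $h$. Here $Z=\mR^2$ (an oscillator) or $Z=S^2$ (a spin). Outside the active loops the energy of a carrier is $E=p$. In the loop $(x,\pm)$ it is defined by the dispersion relation
\begin{equation}\label{disp}
p=E\pm\chi(s)\,b(E)\,w(z_x),
\end{equation}
where $\chi$ is supported in $(1,2)$. The system is given by the smooth Hamiltonian
\begin{equation}\label{ham}
H=\sum_x h(z_x)+\sum_i E_i .
\end{equation}
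Its flow is defined for all times unless a carrier hits a cut line, which happens on a null set.

The main example is $h=P^2/2+U(Q)$, $b(E)=E$, $w=w(Q)$. Then $E=p/(1\pm\chi(s)w(Q))$. So the carriers are photons in optical fibres whose refractive index depends on the displacement of the local oscillator. The precise assumptions are listed in Section \ref{s:ass}.

\smallskip
{\bf Gibbs states.} The {\it cell} $x$ consists of the site $x$ and the five channels that end at $x$. Let $n_x$ be the number of carriers in it and $e_x$ its total energy. The Gibbs measure $\mu_{a,T}$ of a cell, $a,T>0$, has density proportional to $(a/T)^{n_x}e^{-e_x/T}$ with respect to the grand canonical Liouville measure. We use the same symbol for the product over the cells.

Given $z_x$, the carriers form a Poisson process of intensity $(a/T)e^{-E/T}dp\,ds$. The Jacobians $dp/dE=1\pm\chi b'w$ of the two active loops add up to $2$. Hence $z_x$ has density proportional to $e^{-h/T}$, the number $n_x$ is Poisson with mean $\ell a$, and the mean of $e_x$ is $\ell aT+\bar h(T)$. Here $\bar h(T)$ is the mean energy of a site.

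As in Gibbs states, we always take the initial transversal coordinates uniform, independent of each other and of the remaining variables. We denote the configuration of these remaining variables by $\omega$, its law at time $t$ by $f_t$, and the relative entropy by $\Ent(\cdot|\cdot)$. The initial condition is the only source of randomness.

\subsection{Main results: the limiting dynamics}

First let the system be isolated, with $x\in\mZ/N\mZ$. Consider on the circle $r\in\mR/\mZ$ the equations
\begin{equation}\label{pde}
\ell\,\partial_\tau a=\partial_r^2a,\qquad \partial_\tau\big(\ell aT+\bar h(T)\big)=\partial_r^2(aT).
\end{equation}
Given the first one, the second reads $(\ell a+\bar h'(T))\partial_\tau T=a\,\partial_r^2T+2\,\partial_ra\,\partial_rT$. By the maximum principle and standard parabolic theory, smooth positive initial data have a global smooth positive solution. We fix such a solution and put
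$$\psi_\tau=\bigotimes_x\mu_{a(\tau,x/N),\,T(\tau,x/N)}.$$

\begin{theo}\label{t:heat}
Let $\Ent(f_0|\psi_0)=o(N)$. Then $\Ent(f_{N^2\tau}|\psi_\tau)=o(N)$ for every $\tau\geq0$. In particular, for any continuous function $\phi$,
$$
\frac1N\sum_x\phi(x/N)\,e_x(N^2\tau)\to\int\phi(r)\,\big(\ell aT+\bar h(T)\big)(\tau,r)\,dr\quad\mbox{in probability.}
$$
\end{theo}

If the initial density $a$ is constant, it stays so, and (\ref{pde}) becomes the heat equation
$$
c(T)\,\partial_\tau T=\kappa\,\partial_r^2T,\qquad c(T)=\ell a+\bar h'(T),\qquad \kappa=a.
$$
The heat capacity $c(T)$ is that of the whole system, oscillators included.

\subsection{Main results: the energy transport}

Now keep the cells $1,\ldots,N-1$ and connect the extreme vertices to semi-infinite straight leads. The incoming leads end with the channels $R_0$ and $L_N$. They are filled with independent Poisson gases of density $a$ and temperatures $T_0\geq T_1>0$. The outgoing leads begin with $L_1$ and $R_{N-1}$. The whole system is again Hamiltonian. The initial state of the cells is a product of Gibbs measures with arbitrary parameters. Put
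$$
\delta=T_0-T_1,\qquad \bar T(r)=T_0-\delta r.
$$
The flows of carriers and of energy through the edge $(x,x+1)$ are
$$
(j^{\,n}_x,\,j_x)=\sum_{i\in R_x}(1,E_i)-\sum_{i\in L_{x+1}}(1,E_i).
$$
Let $\omega^x$ be the configuration seen from the vertex $x$.

\begin{theo}\label{t:F}
Let $Z=S^2$, and let $a>0$ and $T_0\geq T_1>0$ be arbitrary.

(i) For all $N$ and $x$ the time average of $\MO j_x^{\,n}$ tends to zero, and
$$
\lim_{t\to\infty}\frac1t\int_0^t\MO j_x(t')\,dt'=\kappa\,\frac{T_0-T_1}{N},\qquad\kappa=a .
$$

(ii) For any $\phi\in C[0,1]$ and any bounded continuous function $G$ of finitely many cells,
$$
\lim_{N\to\infty}\limsup_{t\to\infty}\Big|\frac1{Nt}\int_0^t\sum_x\phi(x/N)\,\MO G(\omega^x_{t'})\,dt'-\int_0^1\phi(r)\,\mu_{a,\bar T(r)}(G)\,dr\Big|=0 .
$$
\end{theo}

By (ii), in the stationary regime the spins and the gas near the point $rN$ are in equilibrium at the temperature $\bar T(r)$. So (i) is the Fourier law $Nj=-\kappa\,\bar T'$. The same $\kappa$ is given by the Green-Kubo formula for the heat flow, that is, for the energy flow less its convective part.

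\begin{prop}\label{p:GK}
Let the isolated system start from $\mu_{a,T}$, and let $\mathcal J=\sum_x(j_x-Tj^{\,n}_x)$. Then
$$\frac1{NT^2}\int_0^\infty\MO\mathcal J(t)\mathcal J(0)\,dt=\kappa .$$
\end{prop}

Let us state the limits of these results. The junction (\ref{baker}) is designed so that its symbolic dynamics is exactly Bernoulli and is not disturbed by the interaction. Because of this, $\omega_t$ is a Markov process of gradient type, and we use this throughout. The proofs do not cover dispersing billiards, nor the lattice of \cite{Dym} without thermostats. For those systems the problem remains open. Theorem \ref{t:F} is proved for spins only. It describes the stationary regime by time averages, and we do not claim uniqueness of a stationary measure.

Heat is transported by the gas, and Theorem \ref{t:F}(i) and Proposition \ref{p:GK} hold also for $w=0$. The substance of the paper is in Theorems \ref{t:heat} and \ref{t:F}(ii), which fail for $w=0$. A junction never changes an energy, so all thermalization comes from the Hamiltonian interaction (\ref{disp}).

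The proofs rest on two new ingredients. The first is Theorem \ref{t:LE}, which classifies all states without entropy production, singular ones included. It plays the role that the ergodic theorems of \cite{OVY,FFL} play for systems with noise. Given it, Theorem \ref{t:heat} follows by Yau's relative entropy method \cite{Yau} with a truncation of the energies.

The second is Proposition \ref{p:EP}, a sharp upper bound for the entropy production weighted by $\bar T$. We match it with a lower bound, and equality forces local equilibrium. This argument needs neither a bound on the entropy of the stationary regime nor higher moments of the energy. The weight is suggested by the ballistic free energy of continuum thermodynamics \cite{BMP,CF}. The density is controlled by the $H^{-1}$ method \cite{CY}.

\subsection{Assumptions and agreements}\label{s:ass}

{\bf Assumptions.} The following hypotheses are in force everywhere.

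\smallskip
{\bf HZ.} {\it The function $h\geq0$ is smooth and proper, and $e^{-h/T}$ is integrable for all $T>0$. Its only critical points are the minimum and, if $Z=S^2$, the maximum. The period of the orbit $\{h=c\}$ takes each of its values on a null set of levels $c$.}

\smallskip
{\bf HC.} {\it We have $\chi\in C_0^\infty(1,2)$, $w\in C^\infty(Z)$, $b\in C^\infty[0,\infty)$ and $b(0)=0$. The derivative $b'$ is bounded, and $|\chi(s)b'(E)w(z)|\leq1/2$.}

\smallskip
Thus the speed of a carrier lies in $[2/3,2]$. The flow extends smoothly to carriers of zero energy, which exert no force. Let a single carrier of energy $E\geq0$ enter the loop $(x,+)$ when the site is in the state $z$. Denote by $\Sigma(E,z)=(E',z')$ the energy and the state at the moment of exit.

\smallskip
{\bf HN.} {\it (a) For each $E>0$ the function $z\mapsto h(z')$ is non-constant on every periodic orbit of $h$, and $z'$ is a regular point of $h$ whenever $z$ is critical. (b) For $E=0$ the time of passage through the loop is non-constant on every periodic orbit of $h$.}

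\smallskip
In Appendix \ref{a:ex} we verify these hypotheses for anharmonic oscillators and for spins.

\smallskip
{\bf Agreements.} 1) Constants $C,c>0$ do not depend on $N$ and may change from line to line. Dependence on other varying parameters is shown by a subscript.

2) $\Delta$ is the discrete Laplacian, and $\|\cdot\|$ applied to measures is the variation norm.

3) We write $\bu_x=(n_x,e_x)$ and $\bc(E)=(1,E)$.

4) The flow of $h$ on $Z$ is called the free flow.

\section{The limiting dynamics}

\subsection{The reduced process and the entropy production}

We call the last unit segments of the five channels ending at $x$ the {\it ports} of $x$. In a port a carrier has unit speed and does not interact. During $(t,t+1]$ a carrier reaches at most one vertex, and it reaches $x$ exactly when it is in a port of $x$ at time $t$. Passing an active loop takes time at most $7/2$. Hence
\begin{equation}\label{exit}
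\mbox{a carrier in the cell $x$ at time $t$ is in a port of $x$ at one of the times }t,\ldots,t+3.
\end{equation}
Put $\bF_x=\sum\bc(E_i)$, where the sum is over the carriers in the ports of $x$.

The base $5$ digits of the initial coordinates $\xi_i$ are independent and uniform. By (\ref{baker}) each digit is used once, and the transversal coordinates affect $\omega_t$ in no other way. So $\omega_t$ is a Markov process in which a carrier at a vertex chooses its outgoing channel uniformly and independently of the past.

Let $\Phi_t$ be the {\it reflecting flow}, in which every carrier leaves a vertex through the channel with the same number as the incoming one. Under $\Phi_t$ each edge and each loop is a closed circle, and the measures $\mu_{a,T}$ are invariant. Let $\RR_x$ be the Markov operator that sends each carrier in the ports of $x$ to a uniformly chosen port, keeping its energy and its distance to $x$. It is a conditional expectation for any Gibbs measure of the cell. Put $\RR_I=\prod_{x\in I}\RR_x$. Let $\RR^d$ denote the same operation at all vertices, applied only to the carriers within distance $d$ of the vertex. Then
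\begin{equation}\label{step}
f_{t+d}=\Phi_d\RR^df_t,\qquad 0\leq d\leq1 .
\end{equation}
Energy and carriers pass from one cell to another only at the vertices. Therefore
\begin{equation}\label{drift}
\MO[\bu_x(t+1)\,|\,\omega_t]=\bu_x(t)+\tfrac15\Delta\bF_x(t).
\end{equation}
From (\ref{step}) we also obtain the following property.

\smallskip
{\bf (S)} {\it For $t\geq1$ the law $f_t$ is invariant under the exchange of the contents of $L_x$ and $R_x$. The mean energy distribution of the carriers in each of them is one fifth of that in the ports of $x$ at time $t-1$.}

\smallskip
For a set $I$ of vertices let $f_t^I$ be the marginal on the cells of $I$. Define the {\it entropy production}
$$\sigma_t(I)=\Ent(f_t^I\,|\,\RR_If^I_t),$$
and write $\sigma_t$ when $I$ consists of all vertices. This is the mean relative entropy of the port numbers, given all other data in $I$, with respect to the uniform product law. Relative entropy is convex, and it is superadditive with respect to a product law. Hence
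\begin{equation}\label{super}
\sum_k\sigma_t(I_k)\leq\sigma_t(I)\qquad\mbox{for disjoint }I_k\subset I.
\end{equation}
For any Gibbs measure $\mu$ we have $\Ent(f_t^I|\mu)=\Ent(\RR_If_t^I|\mu)+\sigma_t(I)$. Finally, for a function $\varphi$ of the cells in $I$, the variational formula for the entropy gives
\begin{equation}\label{DV}
\sigma_t(I)\geq\MO\varphi-\MO\log\RR_Ie^{\varphi}.
\end{equation}

\subsection{Locally stationary states}

Consider configurations on the infinite lattice with finitely many carriers in each cell and with energies in $[0,\infty)$. We regard the edges and the loops as circles and use the topology of local weak convergence, so that $\Phi_t$ is continuous. A probability measure on this space is called {\it locally stationary} if it is invariant under all $\Phi_t$ and all $\RR_x$.

\begin{lem}\label{l:lim}
Let $t_N\to\infty$. Assume that
$$\int_0^{t_N}\sigma_t\,dt=o(Nt_N),\qquad \int_0^{t_N}\sum_x\MO|\bu_x|\,dt\leq CNt_N.$$
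Let $(t,x)$ be uniformly distributed in $[0,t_N]\times\{\mbox{vertices}\}$. Then the laws of $(t/t_N,x/N,\omega^x_t)$ are tight. Every limit point has the form $d\tau\,dr\,\nu_{\tau,r}(d\omega)$, where almost all $\nu_{\tau,r}$ are locally stationary.
\end{lem}

\begin{proof}
Tightness follows from the second assumption, since $h$ is proper. Fix an interval $I$. By (\ref{super}) and Pinsker's inequality, the average over $(t,x)$ of $\|\RR_{x+I}f_t^{x+I}-f_t^{x+I}\|$ tends to zero. The same holds for any partial randomization $\RR'$ of these ports, because $\RR'\RR_{x+I}=\RR_{x+I}$. By (\ref{step}), $f_{t+d}$ and $\Phi_df_t$ are then close on average on any fixed collection of edges, loops and sites around $x$. So $\nu_{\tau,r}$ is invariant under the reflecting flow.

Since carriers move with positive speed, such a measure almost surely has no carrier at an endpoint of a port. Off this null event $\RR_x$ acts continuously, so the invariance under $\RR_x$ passes to the limit as well.
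\end{proof}

The same remark shows that $\bu_x$, $\bF_x$ and similar observables are almost surely continuous for the limiting measures.

We call a state {\it cold}, of density $a\geq0$, if all carriers have zero energy and, given the sites, they form a Poisson process. Its intensity is $a(1\pm\chi b'(0)w)\,ds$ in the active loops and $a\,ds$ elsewhere. To a cold state we assign the temperature $T=0$.

\begin{theo}\label{t:LE}
Every locally stationary measure is a mixture of Gibbs states $\mu_{a,T}$, $a,T>0$, and of cold states.
\end{theo}

The proof is postponed to Section \ref{s:LE}.

\subsection{Proof of Theorem \ref{t:heat}}

Fix a bounded interval of macroscopic times. Constants may depend on the solution of (\ref{pde}) in this interval. Put $\la=(\log(a/T),-1/T)$. Let $\Pi(\la)$ be the logarithm of the partition function of a cell, and let $\Pi_0(\la)=\int_0^\infty e^{\la\cdot\bc(E)}dE$. Then $\bar\bu:=\nabla\Pi(\la)$ is the Gibbs mean of $\bu_x$, and $\nabla\Pi_0=(a,aT)$. Equations (\ref{pde}) read
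\begin{equation}\label{pde2}
\partial_\tau\nabla\Pi(\la)=\partial_r^2\,\nabla\Pi_0(\la).
\end{equation}
Primes denote $r$-derivatives, and all coefficients are evaluated at $(t/N^2,x/N)$.

\smallskip
{\it Step 1. The entropy balance.} Put $\HH(t)=\Ent(f_t|\psi_{t/N^2})$ and fix a homogeneous Gibbs state $\mu$. The entropy inequality gives $\Ent(f_0|\mu)\leq CN$ and $\sum_x\MO|\bu_x(0)|\leq CN$. Both bounds persist in time, so $\HH(t)\leq CN$. By (\ref{step}), $\Ent(f_t|\mu)$ is non-increasing and $\Ent(f_t|\mu)-\Ent(f_{t+1}|\mu)=\sigma_t$. Hence $\int_0^\infty\sigma_tdt\leq CN$, and Lemma \ref{l:lim} applies with $t_N=N^2\tau$.

The function $\log(d\psi/d\mu)$ is affine in the variables $\bu_x$. So $\HH(t+d)\leq\HH(t)+C$ for $d\leq1$. By (\ref{drift}) and summation by parts,
\begin{equation}\label{bal}
\HH(t+1)-\HH(t)=-\sigma_t-\frac1{N^2}\sum_x\MO\Big[\partial_\tau\la\cdot(\bu_x-\bar\bu)+\tfrac15\la''\cdot\bF_x\Big]+O(N^{-2}).
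\end{equation}

Take $M\geq1$ and put $\bc_M(E)=\bc(\min(E,M))$, $g_x=\la'\cdot\bc_M$. We apply (\ref{DV}) to
$$
\varphi=\frac1N\sum_x\Big(\sum_{i\in L_{x+1}}g_x(E_i)-\sum_{i\in R_{x-1}}g_x(E_i)\Big).
$$
A carrier in a port of $x$ contributes to $\log\RR^1e^\varphi$ the amount
$$\log\frac{3+2\cosh(g_x/N)}{5}\leq\frac{g_x^2}{5N^2}+C_MN^{-4}.$$
By (S) and summation by parts, $\MO\varphi$ equals $-\frac{2}{5N^2}\sum_x\MO\sum_{\rm ports}\la''\cdot\bc_M(E_i)$, taken at time $t-1$, up to an error $C_MN^{-2}$. We insert these bounds into (\ref{bal}) and integrate in time. This gives
\begin{equation}\label{bal2}
\frac{\HH(N^2\tau)}N\leq\frac1{N^3}\int_0^{N^2\tau}\sum_x\MO\Xi_x\,dt+o(1),
\end{equation}
where
$$
\Xi_x=-\partial_\tau\la\cdot(\bu_x-\bar\bu)+\frac15\sum_{i\in\text{ports of }x}\Big[\la''\cdot(2\bc_M-\bc)+(\la'\cdot\bc_M)^2\Big](E_i).
$$
Since $\min(E,M)^2\leq ME$, we have $|\Xi_x|\leq CM(1+|\bu_x|)$.

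\smallskip
{\it Step 2. Replacement by Gibbs means.} Choose $\varrho>0$ such that the closed $\varrho$-neighbourhood of the range of $\bar\bu$ consists of Gibbs means. For $\bv=\nabla\Pi(\tilde\la)$ let $\Omega_M(\bv)$ be the mean of $\Xi_x$ under the Gibbs measure with parameter $\tilde\la$. In the neighbourhood, $\Omega_M$ differs by at most $Ce^{-cM}$ from
$$
\Omega(\bv)=-\partial_\tau\la\cdot(\bv-\bar\bu)+\la''\cdot\nabla\Pi_0(\tilde\la)+\la'\cdot\nabla^2\Pi_0(\tilde\la)\la'.
$$
The value $\Omega(\bar\bu)=\partial_r(\la'\cdot\nabla\Pi_0(\la))$ has zero integral in $r$. The gradient of $\Omega$ in $\tilde\la$ at $\tilde\la=\la$ equals $-\partial_\tau\nabla\Pi(\la)+\partial_r^2\nabla\Pi_0(\la)$, which vanishes by (\ref{pde2}).

Let $\Xi^K_x$ and $\bu^K_x$ be averages over the cells $x+1,\ldots,x+K$, with the coefficients frozen at $x$. For fixed $K$ we may replace $\Xi_x$ by $\Xi_x^K$ in (\ref{bal2}). Put $\Theta(\bv)=\min(|\bv|,|\bv|^2)$. Treating separately the cases $|\bu^K_x-\bar\bu|\leq\varrho$ and $|\bu^K_x-\bar\bu|>\varrho$, we get
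$$
\Xi^K_x-\Omega(\bar\bu)\leq CM\,\Theta(\bu_x^K-\bar\bu)+Ce^{-cM}+\big|\Xi^K_x-\Omega_M(\bu^K_x)\big|\,\mathbf 1_{\{|\bu^K_x-\bar\bu|\leq\varrho\}}.
$$

The last term is bounded. We claim that its space-time average vanishes when $N\to\infty$ and then $K\to\infty$. Indeed, take a limit point from Lemma \ref{l:lim}. The bound $\Ent(f_t|\mu)\leq CN$ and lower semicontinuity show that its one-cell marginal has finite relative entropy. So it has no carriers of zero energy. By Theorem \ref{t:LE} it is a mixture of Gibbs states and of states without carriers. For the former the term tends to zero by the law of large numbers. For the latter the indicator vanishes.

By Bernstein's inequality there is $c>0$ such that the $\psi$-mean of $\exp(cK\Theta(\bu^K_x-\bar\bu))$ is at most $C$, for each $K$ and large $N$. Disjoint blocks are independent under $\psi$. So the entropy inequality gives
$$\sum_x\MO\Theta(\bu_x^K-\bar\bu)\leq C\HH(t)+CN/K.$$

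\smallskip
{\it Step 3. Conclusion.} Put $y(\tau)=\limsup_N\HH(N^2\tau)/N$. Letting $N\to\infty$ and then $K\to\infty$ in (\ref{bal2}), we find
$$
y(\tau)\leq CM\int_0^\tau y(\tau')\,d\tau'+Ce^{-cM},\qquad\mbox{so that}\qquad y(\tau)\leq Ce^{(C\tau-c)M}.
$$
Letting $M\to\infty$ gives $y=0$ on $[0,c/2C]$. The length of this interval depends only on the solution of (\ref{pde}). So we can repeat the argument and cover the whole time interval. The law of large numbers follows from the entropy inequality, since under the product measure $\psi_\tau$ deviations have exponentially small probability. \qed

\section{The energy transport}

Until Section \ref{s:GK} we consider the open system with $Z=S^2$. Relation (\ref{step}) still holds, with $R_0$ and $L_N$ refilled from the leads. At each time the contents of these two channels are Poisson and independent of everything else. Relation (\ref{drift}) holds for $1\leq x\leq N-1$ if we put $\bF_0=5(a,aT_0)$ and $\bF_N=5(a,aT_1)$.

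We write $\lan X\ran=t_N^{-1}\int_0^{t_N}\MO X(t)\,dt$. The relations below that involve $\lan\cdot\ran$ hold up to errors which vanish as $t_N\to\infty$ with $N$ fixed. We take $t_N$ so large that these errors are below $N^{-3}$, and otherwise arbitrary, and we omit them. It suffices to prove Theorem \ref{t:F}(ii) along all such sequences.

\subsection{The mean energy flow}

The energy of a carrier depends on the site only through $w$. Hence $\dot E_i=\partial_wE_i\,\{w,h\}$. As $Z$ is compact, $|\dot E_i|\leq CE_i$. With (\ref{exit}) this gives
\begin{equation}\label{uF}
|\bu_x(t)|\leq C+C\sum_{k=0}^3|\bF_x(t+k)|.
\end{equation}
Multiply (\ref{drift}) by $x(N-x)$ and sum over $x$. Since $\bu_x\geq0$, the time averages of $\MO\bF_x$ are bounded for fixed $N$. By (\ref{uF}) so are those of $\MO\bu_x$. The mean total energy and number of carriers can grow only at a bounded rate, so this implies $\MO\bu_x(t)=o(t)$. Then (\ref{drift}) yields $\Delta\lan\bF_x\ran=0$, that is,
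\begin{equation}\label{lin}
\lan\bF_x\ran=5\big(a,\ a\bar T(x/N)\big).
\end{equation}
By (S), $\lan(j_x^{\,n},j_x)\ran=\frac15\lan\bF_x-\bF_{x+1}\ran=(0,a\delta/N)$. This proves Theorem \ref{t:F}(i). From (\ref{uF}) and (\ref{lin}) we also get $\lan|\bu_x|\ran\leq C$.

\subsection{The entropy production in the stationary regime}

\begin{prop}\label{p:EP}
We have $\lan\sigma\ran\leq a\delta^2/(NT_0T_1)$ and
\begin{equation}\label{wEP}
NT_1\lan\sigma\ran+\delta\sum_{y=1}^{N-1}\lan\sigma([1,y])\ran\leq a\delta\log\frac{T_0}{T_1}=a\delta^2\int_0^1\frac{dr}{\bar T(r)}.
\end{equation}
\end{prop}

\begin{proof}
For a collection $A$ of cells and channels let $S_t(A)$ be the entropy of the marginal of $f_t$ on $A$ relative to $\mu_{a,T_0}$. For a channel $X$ of an edge put $S_t(X|A)=S_t(X\cup A)-S_t(A)$. Since $X$ is an independent factor of $\mu_{a,T_0}$, this quantity is nonnegative and increases with $A$. We have $S_t(R_0)=0$ and
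$$S_t(L_N)=D:=a\Big(\log\frac{T_0}{T_1}-\frac{\delta}{T_0}\Big).$$
All these entropies are finite, since the total one grows by at most $D$ per unit time.

Let $A_y$ be the union of the cells $1,\ldots,y$, and let $B_y$ be $A_y$ without $R_0$ and $L_{y+1}$. Put $\rho_y=S_{t+1}(R_y|B_y)$ for $y\leq N-1$, and $\rho_N=D$. The map $\Phi_1$ sends $A_y$ onto $B_y\cup R_y\cup L_1$ and preserves the reference measure. Hence by (\ref{step})
$$
S_t(A_y)=\sigma_t([1,y])+S_{t+1}(B_y\cup R_y\cup L_1)\geq\sigma_t([1,y])+S_{t+1}(B_y)+\rho_y .
$$
On the other hand, $R_0$ is independent of the rest, so
$$
S_{t+1}(A_y)=S_{t+1}(B_y)+S_{t+1}(L_{y+1}|B_y)\leq S_{t+1}(B_y)+\rho_{y+1}.
$$
For $y=N-1$ the last step is an equality. For $y<N-1$ we first replaced $L_{y+1}$ by $R_{y+1}$, using (S), and then enlarged $B_y$ to $B_{y+1}$. Thus
\begin{equation}\label{tele}
\sigma_t([1,y])\leq S_t(A_y)-S_{t+1}(A_y)+\rho_{y+1}-\rho_y .
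\end{equation}
Sum over $y$ and average in time. As $S_t\geq0$ and $\rho_1\geq0$, we get $\sum_y\lan\sigma([1,y])\ran\leq D$.

Next, $\rho_{N-1}\geq S_{t+1}(R_{N-1})$. The latter is at least the mean logarithm of the density of the gas $(a,T_1)$ with respect to the gas $(a,T_0)$, that is,
$$\MO\sum_{i\in R_{N-1}}\Big(\log\frac{T_0}{T_1}-\frac{\delta E_i}{T_0T_1}\Big).$$
By (S) and (\ref{lin}), the time average of this expression is $D-a\delta^2/(NT_0T_1)$. So (\ref{tele}) with $y=N-1$ gives the first assertion. The left side of (\ref{wEP}) is then at most $a\delta^2/T_0+\delta D=a\delta\log(T_0/T_1)$.
\end{proof}

Now Lemma \ref{l:lim} applies. Fix a limit point and put $\nu_r=\int_0^1\nu_{\tau,r}\,d\tau$. By Theorem \ref{t:LE}, for almost every $r$ the measure $\nu_r$ is a mixture of states with a random density $\alpha\geq0$ and a random temperature $T\geq0$. Let $\mathbf E_r$ denote the expectation in this mixture. It remains to prove that $\alpha=a$ and $T=\bar T(r)$ almost surely.

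\subsection{The density}

Let $m_x$ be the number of carriers in the ports of $x$, with $m_0=m_N=5a$. Put $v_x=n_x-\ell a$ and $|v|_{-1}^2=\sum_xv_x\big((-\Delta)^{-1}v\big)_x$, with zero boundary conditions.

In this norm the move of one carrier along an edge has squared length at most $1$. Its mean move from a port has squared length $2/25$. So in one time step a carrier in a port contributes a variance at most $\frac25-\frac2{25}=\frac8{25}$. The two leads contribute at most $2a$. By (\ref{drift}),
$$
\MO\big[|v(t+1)|_{-1}^2\,\big|\,\omega_t\big]-|v|^2_{-1}\leq\sum_{x=1}^{N-1}\Big(\frac8{25}m_x-\frac25v_x(m_x-5a)\Big)+\frac1{25}\sum_{x=0}^{N-1}(m_{x+1}-m_x)^2+2a .
$$
We average in time and use $\lan m_x\ran=5a$. This yields
\begin{equation}\label{H-1}
\sum_{x=1}^{N-1}\lan q_x\ran\leq\sum_{x=1}^{N-1}\Big(2a\lan n_x\ran+\frac85a\Big)+C,\qquad q_x=\frac25n_xm_x-\frac2{25}m_x^2+\frac2{25}m_xm_{x+1},
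\end{equation}
where the last term of $q_x$ is omitted for $x=N-1$.

Since $n_x\geq m_x$, we have $q_x\geq\frac8{25}m_x^2$. Hence $\sum_x\lan m_x^2\ran\leq CN$, and by (\ref{exit}) also $\sum_x\lan n_x^2\ran\leq CN$. So the means of $m_x$ and $n_x$ pass to the limit. In particular $\int\mathbf E_r\alpha\,dr=a$.

In a Gibbs or cold state of density $\alpha$, the numbers $m_x$, $n_x-m_x$, $m_{x+1}$ are independent and Poisson, with means $5\alpha$, $(\ell-5)\alpha$, $5\alpha$. So the mean of $q_x$ is $2\ell\alpha^2+\frac85\alpha$. By Fatou's lemma, (\ref{H-1}) gives $\int\mathbf E_r\alpha^2dr\leq a^2$. Therefore $\alpha=a$ almost surely.

Applying Fatou's lemma to the second component of (\ref{lin}), we now get
\begin{equation}\label{fatou}
\mathbf E_rT\leq\bar T(r)\qquad\mbox{for almost every }r.
\end{equation}

\subsection{The temperature}

Call a smooth function $g:\mR\to\mR$ {\it admissible} if $|g'|\leq1$, $g$ is constant near $+\infty$ and near $-\infty$, and $g(y)=y$ on $[\log T_1,\log T_0]$.

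\begin{lem}\label{l:log}
For admissible $g$, the function $\Lambda(r)=\mathbf E_r\,g(\log T)$ equals $\log\bar T(r)$ almost everywhere.
\end{lem}

The lemma completes the proof of Theorem \ref{t:F}. Indeed, take admissible $g_1,g_2$ such that $g_1>g_2$ outside $[\log T_1,\log T_0]$, including at $-\infty$. Their means coincide, so $T\in[T_1,T_0]$ almost surely. Hence $\mathbf E_r\log T=\log\bar T(r)$. By (\ref{fatou}) and the strict concavity of the logarithm, $T=\bar T(r)$ almost surely. Thus $\nu_r=\mu_{a,\bar T(r)}$ for every limit point, which is assertion (ii).

\begin{proof}[Proof of Lemma \ref{l:log}]
{\it Step 1. A test function.} Put $\Psi(n,e)=\zeta(n)\,g(\log(e/n))$, where $\zeta\in C_0^\infty(0,\infty)$ equals $1$ near $a$. The functions $\Psi$, $\partial_n\Psi$ and $e\,\partial_e\Psi$ are bounded.

For $k\in\{0,1\}$ let $X_i^k$ be the pair (number of carriers, their energy) in the channel $L_i$ if $i\equiv k \pmod 2$, and in the channel $R_{i-1}$ otherwise. If $i\equiv k$, then $X^k_i,X^k_{i+1}$ describe $L_i,R_i$, and their exchange preserves the law by (S). If $i\not\equiv k$, they describe $R_{i-1},L_{i+1}$, which are two ports of the vertex $i$. Fix $K$ and put
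$$
\Lambda_j=\sum_{k=0,1}\Big\lan\Psi\Big(\frac1K\sum_{i=j}^{j+K-1}X^k_i\Big)\Big\ran,\qquad 2\leq j\leq N-K.
$$
For $2\leq j<N-K$ and $j\leq i<j+K$ let
$$
W^k_j=\sum_{l=j}^{j+K}X^k_l,\qquad \varphi^k_{ji}=\Psi\Big(\frac{W^k_j-X^k_i}K\Big)-\Psi\Big(\frac{W^k_j-X^k_{i+1}}K\Big).
$$
The sum of $\lan\varphi^k_{ji}\ran$ over $i$ and $k$ telescopes to $\Lambda_{j+1}-\Lambda_j$. Each $\varphi^k_{ji}$ is odd under the exchange of $X_i^k$ and $X_{i+1}^k$. So the terms with $i\equiv k$ have zero mean. Let $\varphi_j$ be the sum of the remaining $K$ terms. It depends on the cells in $I_j=[j-1,j+K]$, and
\begin{equation}\label{grad}
\lan\varphi_j\ran=\Lambda_{j+1}-\Lambda_j,\qquad\RR_{I_j}\varphi_j=0 .
\end{equation}

\smallskip
{\it Step 2. Its variance.} In a Gibbs or cold state of density $a$, the variables $X^k_i$ are independent and identically distributed. The terms of $\varphi_j$ are orthogonal, since the exchange that changes the sign of one term leaves the others unchanged.

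Let $T>0$. As $K\to\infty$, the variable $K\varphi^k_{ji}$ approaches $\nabla\Psi(a,aT)\cdot(X^k_{i+1}-X^k_i)$ in $L^2$. Here $\nabla\Psi(a,aT)\cdot X$ is the sum of $g'(\log T)(E-T)/(aT)$ over the carriers of a channel. Its variance is $g'(\log T)^2/a\leq1/a$. For $T=0$ the limit is zero.

Moreover, $|\varphi^k_{ji}|\leq Cn'/K+C\min(1,e'/e'')$. Here $n'$ and $e'$ are the number and the energy of the carriers in the two exchanged channels, and $e''$ is the energy in the other $K-1$ channels. The law of this bound does not depend on $T>0$, and its second moment is at most $CK^{-2}$. For $T=0$ only the first summand is needed. By dominated convergence,
\begin{equation}\label{var}
\limsup_{K\to\infty}K\,\nu_r(\varphi_j^2)\leq2/a,\qquad K\,\nu_r(\varphi_j^2)\leq C .
\end{equation}

\smallskip
{\it Step 3. Boundary values.} Fix $y$ and consider the string of channels
$$R_0,\ldots,R_{y-1},L_y,\ldots,L_1.$$
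By Pinsker's inequality, a fixed permutation of the ports at the vertices $1,\ldots,y$ changes the marginal of $f_t$ on their cells by at most $C\sqrt{\sigma_t}$. Exchange the ports $0$ and $1$ at the vertices $1,\ldots,y-1$ and apply (\ref{step}). We see that, up to this error, in unit time the law of the string is shifted by one place, and a new independent Poisson entry appears in $R_0$.

After $2y$ steps all entries are independent samples of the left reservoir, up to an error whose time average is at most $C_y\sqrt{\lan\sigma\ran}\to0$. The right end is treated in the same way. So, as $N\to\infty$ and then $K\to\infty$,
\begin{equation}\label{bdry}
\Lambda_2\to2\log T_0,\qquad\Lambda_{N-K}\to2\log T_1 .
\end{equation}

\smallskip
{\it Step 4. Comparison with (\ref{wEP}).} By (\ref{super}), the sum of $\sigma_t(I_j)$ over the intervals $I_j\subset[1,y]$ is at most $(K+2)\sigma_t([1,y])$. Put $\bar T_j=\bar T((j+K)/N)$, so that $N\bar T_j=NT_1+\delta(N-j-K)$. Then (\ref{wEP}) gives
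\begin{equation}\label{upper}
\sum_jN\bar T_j\lan\sigma(I_j)\ran\leq(K+2)\,a\delta^2\int_0^1\frac{dr}{\bar T}.
\end{equation}
By (\ref{DV}) and (\ref{grad}), for $|\theta|\leq1$ we have
$$
\lan\sigma(I_j)\ran\geq\theta(\Lambda_{j+1}-\Lambda_j)-\frac{\theta^2}2\lan\RR_{I_j}\varphi_j^2\ran-C_K|\theta|^3 .
$$
Take $\phi\in C^1[0,1]$ and choose $\theta=K\phi(j/N)/(N\bar T_j)$. We insert this bound into (\ref{upper}), divide by $K$ and sum by parts. Then we let $N\to\infty$ and $K\to\infty$. Using (\ref{var}), (\ref{bdry}) and the law of large numbers in each component of $\nu_r$, we obtain
$$
2\phi(1)\log T_1-2\phi(0)\log T_0-2\int_0^1\phi'\Lambda\,dr-\int_0^1\frac{\phi^2}{a\bar T}\,dr\leq a\delta^2\int_0^1\frac{dr}{\bar T}.
$$
Since $\bar T'=-\delta$, this is the same as
$$
-2\int_0^1\phi'\,(\Lambda-\log\bar T)\,dr\leq\int_0^1\frac{(\phi+a\delta)^2}{a\bar T}\,dr .
$$
Put $\phi=-a\delta+\varepsilon\phi_1$ and let $\varepsilon\to0$ from both sides. We find $\int\phi_1'(\Lambda-\log\bar T)\,dr=0$ for every $\phi_1\in C^1[0,1]$. Hence $\Lambda=\log\bar T$ almost everywhere.
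\end{proof}

\subsection{Space-time correlations of the energy flow}\label{s:GK}

\begin{proof}[Proof of Proposition \ref{p:GK}]
We have $\mathcal J=\sum\pm(E_i-T)$, where the sum is over the carriers on the edges and the sign is the direction of motion. The energy of a carrier is constant on an edge. If it entered the edge after time $0$, its direction was chosen symmetrically and independently of the past.

So $\MO[\mathcal J(t)|\omega_0]$ is the sum over those carriers which are on an edge at time $0$ and do not reach a vertex before time $t$. They occupy a set of length $2N\max(1-t,0)$. The energy of a carrier has mean $T$ and variance $T^2$. By the Poisson property,
$$\MO\mathcal J(t)\mathcal J(0)=2NaT^2\max(1-t,0),$$
and the integral of this function is $NaT^2$.
\end{proof}

\section{Proof of Theorem \ref{t:LE}}\label{s:LE}

Let $\nu$ be locally stationary. Carriers on the edges and on the passive loops are called {\it passive}. The sites and the carriers on the active loops are the {\it active variables}. The {\it box} over a finite interval $I$ consists of the edges $(x,x+1)$, the loops and the sites with $x\in I$. The flow $\Phi_t$ acts on each box separately from its complement.

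\subsection{Routings}

Number the carriers of a box in a uniformly random order. A {\it routing} $\pi$ assigns to each of them and to each vertex a permutation of those ports of the vertex which lie in the box. Let $\Phi^\pi_t$ be the flow in which a carrier that arrives through the channel $j$ leaves through the channel $\pi(j)$. Outside the box it coincides with $\Phi_t$.

As $\nu$ is invariant under all $\RR_x$, the port numbers of the carriers are independent and uniform given all other data. So a permutation of the ports, applied to one carrier according to its distance from the vertex, preserves $\nu$. For $t\leq1$ the map $\Phi_t^\pi$ is a composition of such permutations and of $\Phi_t$. Hence all the bijections $\Phi^\pi_t$ preserve $\nu$.

Let $O_I$ be the event that the active loops of the box are empty. By (\ref{exit}), any configuration can be brought into $O_I$ by four successive maps $\Phi_1^\pi$. It suffices to send each active carrier to the passive loop when it reaches its vertex, and to reflect the passive ones. For a given number of carriers there are finitely many such compositions, and the preimages of $O_I$ under them cover all configurations. We conclude:

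\smallskip
{\bf (U)} {\it $\nu(O_I)>0$. If two probability measures on the box are preserved by all $\Phi^\pi_t$ and are proportional on $O_I$, then they coincide.}

\subsection{The passive carriers}

Fix a carrier of the box. Take the routing which reflects all other carriers and sends this one around the cycles
$$R_x\to L_{x+1}\to\mbox{passive loop at }x\to R_x,\qquad x\in I,$$
reflecting it on the active loops. All these cycles have length $l=2+\sqrt2$. If the carrier is passive, the map $\Phi_{-l}\Phi_l^\pi$ moves it by $-l$ along its reflecting circle and changes nothing else.

The circle has length $2$ or $\sqrt2$, so this rotation is irrational. Hence, given all other variables, the law of the position of the carrier is a multiple of the Lebesgue measure on each circle. Exchanging two passive ports of a vertex shows that the multiples on adjacent circles are equal. So the positions of the passive carriers in any box are independent and uniform, given all other variables.

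We now use de Finetti's theorem for marked point processes (\cite{Kal}, Chapter 1). Consider a point process on $\mR\times[0,\infty)$ with finitely many points over bounded intervals. The theorem says that if its law is invariant under measure preserving rearrangements of bounded intervals of $\mR$, then it is a mixture of Poisson processes with intensities $ds\,\Gamma(dE)$. The finite random measure $\Gamma$ is the almost sure limit of the empirical distributions of the marks per unit length.

We apply this to $\nu$ conditioned on any event defined by the active variables. It follows that, given $\Gamma$, the passive carriers form a Poisson process of intensity $ds\,\Gamma(dE)$, independent of the active variables.

The measure $\Gamma$ is not changed by $\Phi_t$ or by $\RR_x$. So almost all conditional measures $\nu(\cdot|\Gamma)$ are locally stationary. From now on we may assume that $\Gamma$ is deterministic. Let $a$ be its total mass.

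\subsection{One site and one carrier}

Let $\gamma_I$ be the law of $(z_y)_{y\in I}$ restricted to the event $O_I$. It is nonzero, and it is invariant under the simultaneous free flow of the sites. Fix $x\in I$ and a bounded function $G\geq0$ of the energies $h(z_y)$, $y\in I\setminus\{x\}$. Let $\gamma$ be the $z_x$-marginal of $G\gamma_I$. It is invariant under the free flow.

\begin{lem}\label{l:scat}
The measure $\Gamma\otimes\gamma$ is invariant under $\Sigma$.
\end{lem}

\begin{proof}
Consider the event that the active loops of the box contain exactly one carrier, and that it is in the loop $(x,+)$. This event and, on it, the function $G$ are invariant under $\Phi_t$. Restrict $G\nu$ to the event and project to the variables $(s,E,z_x)$. We obtain a finite measure invariant under the flow of one site and one carrier in the closed loop.

Exchanging the port of this loop with the port of the passive loop shows that on $\{2<s<3\}$ the measure equals $ds\,\Gamma(dE)\,\gamma(dz)$. So its flux through the section $\{s=3\}=\{s=0\}$ is $\Gamma\otimes\gamma$. The flux of an invariant measure is invariant under the first return map, which is $\Sigma$.
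\end{proof}

\begin{lem}\label{l:exp}
Let $\gamma\neq0$.

(i) If $\Gamma(0,\infty)>0$, then for some $T>0$ the restriction of $\Gamma$ to $(0,\infty)$ is proportional to $e^{-E/T}dE$, and $\gamma$ is proportional to $e^{-h/T}dz$.

(ii) If $\Gamma\{0\}>0$, then $\gamma$ is concentrated on the critical points of $h$.
\end{lem}

\begin{proof}
(i) Restrict $\Gamma\otimes\gamma$ to the invariant set $\{E>0\}$ and disintegrate it over the total energy $\mathcal E=E+h(z)$. The level set of $\mathcal E$ is identified with the domain $\{h<\mathcal E\}\subset Z$. On it $\Sigma$ is an area preserving diffeomorphism, being a Poincar\'e map of a Hamiltonian flow.

Almost every conditional measure is invariant under $\Sigma$ and under the free flow. Hence it is also invariant under the Hamiltonian flow of $h\circ\Sigma$. By HN(a), each periodic orbit of $h$ in the domain contains a point where $\{h,h\circ\Sigma\}\neq0$. Near this point the measure is preserved by two independent divergence-free vector fields. So there it is a constant multiple of the area.

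The free flow carries this property along the whole orbit. The regular points of the domain form a connected set, so the constant is the same everywhere. The critical points carry no mass, because $\Sigma$ maps them to regular points.

In particular, $\gamma$ has no atoms at the critical points. Use the energy $c=h(z)$ and the time $t$ along the orbit as coordinates. Then $dz=dc\,dt$ and $\gamma=\tilde\gamma(dc)\,dt$. We have shown that $\Gamma\otimes\tilde\gamma$ is annihilated by $\partial_E-\partial_c$ in the open rectangle of the variables $(E,c)$. That is, $\Gamma'\otimes\tilde\gamma=\Gamma\otimes\tilde\gamma'$ in the sense of distributions. Therefore $\Gamma'=-\beta\Gamma$ and $\tilde\gamma'=-\beta\tilde\gamma$ for a constant $\beta$. Since $\Gamma$ is finite, $\beta>0$, and we put $T=1/\beta$.

(ii) A carrier of zero energy exerts no force. So on $\{E=0\}$ the map $\Sigma$ shifts $z$ along its free orbit by the passage time. The conditional measures of $\gamma$ on periodic orbits are uniform in $t$, and almost all of them are preserved by this shift. A diffeomorphism $t\mapsto t+k(t)$ of a circle preserves the length only if $k$ is constant. By HN(b) this does not happen on any periodic orbit.
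\end{proof}

\subsection{End of the proof}

Suppose first that $\Gamma(0,\infty)>0$. By Lemma \ref{l:exp} with $G=1$, we have $\Gamma\{0\}=0$ and $\Gamma=(a/T)e^{-E/T}dE$. Now apply the lemma for all $x$ and $G$. It shows that under the normalized measure $\gamma_I$ the energies $h(z_x)$ are independent and have the Gibbs distribution at temperature $T$.

By HZ the frequencies of the sites are then independent and have no atoms. So they are almost surely rationally independent. Invariance under the simultaneous free flow forces the phases to be independent and uniform. Hence on $O_I$ the measure $\nu$ is proportional to $\mu_{a,T}$. By (U) the two measures coincide on the box. As $I$ is arbitrary, $\nu=\mu_{a,T}$.

Suppose next that $\Gamma=a\delta_0$ with $a>0$. By Lemma \ref{l:exp}(ii), $\gamma_I$ is concentrated on configurations of sites at rest. Consider the cold state of density $a$ in the box whose sites have the law $\gamma_I$, normalized. Its sites do not move, and the density of its carriers is inversely proportional to their speed. So it is preserved by all $\Phi^\pi_t$. In this state the probability of $O_I$, given the sites, is the constant $e^{-6a|I|}$. Hence it is proportional to $\nu$ on $O_I$, and by (U) $\nu$ is cold.

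Finally, let $\Gamma=0$. Then there are almost surely no passive carriers. Since any configuration can be brought into $O_I$ by maps that preserve $\nu$, there are no carriers at all. So $\nu$ is cold of density $0$. \qed

\appendix
\section{Appendix: Examples}\label{a:ex}

In both examples $\chi\in C_0^\infty(1,2)$ is nonnegative and not identically zero.

\smallskip
{\bf 1. Anharmonic oscillators.} Let $h=P^2/2+U(Q)$, where $U\geq0$ is even, analytic and not quadratic, and $c\leq U''\leq1/2$. For instance, one can take $U=Q^2/8+\sqrt{1+Q^2}/4$. Let $b(E)=E$, and let $w=w(Q)$ be smooth and odd, with $w'>0$ and $|\chi w|\leq1/2$. Then HC holds. An even potential is determined by its period function, so this analytic function is not constant, and HZ holds.

A carrier with $E>0$ in the loop $(x,+)$ gives
$$\dot P=-U'(Q)+f,\qquad \dot h=Pf,\qquad f=\frac{p\chi w'}{(1+\chi w)^2}\geq0.$$
Count time from the moment when $s=1$. The force acts only for $t\leq3/2$. Choose the phase of the oscillator so that $P(0)=0$ and $Q(0)\leq0$. This includes the rest point.

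Let $M=\max_{[0,t]}P$. On $[0,t]$ we have $Q(t')\leq Mt'$, hence $\dot P(t')\geq-Mt'/2$. So $P(t)\geq M(1-t^2/4)\geq7M/16\geq0$. If $P(t)=0$, then $P$ vanishes on $[0,t]$, and so does $f$. Thus $P>0$ wherever $f>0$, and $h(z')>h(z)$. In particular, the rest point is moved.

If $h(z')$ were constant on a periodic orbit, $\Sigma$ would map this orbit onto a larger one. This is impossible for an area preserving diffeomorphism of the disc $\{h<\mathcal E\}$. So HN(a) holds.

A half-period of the oscillator is at least $\pi\sqrt2>3/2$. So on each orbit there are phases for which $Q>0$ during the whole interaction, and phases for which $Q<0$. For $E=0$ the passage time is larger than $3$ in the first case and smaller than $3$ in the second. This gives HN(b).

\smallskip
{\bf 2. Spins.} Let $Z=\{S\in\mR^3:|S|=1\}$ with the usual bracket. Put
$$h=1+S_3+S_3^2/4,\qquad b(E)=\frac E{1+E},\qquad w=\varepsilon S_1.$$
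Here $\varepsilon>0$ is a small constant that depends only on $\chi$. The free flow $z\mapsto z(t)$ is the precession with frequency $\Omega=1+S_3/2\in[1/2,3/2]$. So HZ and HC hold. Since $\Omega<\pi$ and $\chi\geq0$ is supported in a unit interval, $|\int\chi(s)e^{i\Omega s}ds|\geq c$.

With $s$ as the independent variable, the equation for the spin in the loop $(x,+)$ is
$$\frac{dz}{ds}=(1+\chi b'(E)w)X_h-\chi\, b(E)X_w,\qquad E+h(z)={\rm const},$$
where $X_h,X_w$ are the Hamiltonian vector fields. Along a solution $\frac d{ds}\log b(E)=O(\varepsilon)$, and the derivatives of $b$ are bounded. Therefore
$$
h(z')-h(z)=-\varepsilon\, b(E)\Big(\int\chi(s)\,(X_{S_1}h)(z(s))\,ds+O(\varepsilon)\Big),
$$
and for $E=0$ the passage time equals $3+\varepsilon\big(\int\chi(s)S_1(z(s))\,ds+O(\varepsilon)\big)$. The errors are $O(\varepsilon)$ in $C^1(Z)$, uniformly in $E$.

We have $X_{S_1}h=\pm\Omega S_2$. So on an orbit of radius $\rho$ both integrals are sinusoids of amplitude at least $c\rho$, while the errors oscillate by at most $C\varepsilon\rho$. Linearizing at a pole shows that the pole is displaced by $\varepsilon\, b(E)\big(|\int\chi(s)e^{i\Omega s}ds|+O(\varepsilon)\big)$. Hence HN holds for small $\varepsilon$.

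\end{document}
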